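\documentclass[12pt,reqno]{article}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}
\usepackage[T1]{fontenc}

\newcommand{\R}{{\mathbb R}}
\newcommand{\sign}{\operatorname{sgn}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\mx}[1]{\|#1\|_{\max}}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\begin{document}
\title{Superpolynomial growth factors\\
of Hadamard matrices\\
via the probabilistic method}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $G_H(n)$ be the largest growth factor that can occur when Gaussian
elimination with complete pivoting is applied to a Hadamard matrix of
order~$n$. It is classical that $G_H(n)\ge n$, and a conjecture going back
to Cryer (1968) asserts that equality always holds.

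We disprove this conjecture. There is a constant $c>0$ such that
$G_H(n)\ge n^{c\log_2 n}$ whenever $n$ is a sufficiently large power of two.
In view of Wilkinson's upper bound, which holds for all matrices, only the
value of $c$ can be improved. It follows that the growth factor can be
superpolynomial for orthogonal matrices of every large order.
\end{abstract}

\section{Introduction}\label{sec:intro}

Before each step of Gaussian elimination with complete pivoting, an entry of
largest absolute value in the remaining submatrix is moved to the pivot
position. A nonsingular matrix is \emph{completely pivoted}, or CP, if no
interchanges are needed. Any nonsingular matrix becomes CP after a suitable
permutation of its rows and columns. If $X$ is CP with pivots
$p_1,\ldots,p_n$, then its \emph{growth factor} is
\[g(X):=\max_s |p_s|/|p_1|.\]
This quantity governs the rounding error of the
algorithm~\cite{Higham,Wilkinson}. We write $G(n)$ for the supremum of $g$
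over real CP matrices of order~$n$, and $G_H(n)$ for its maximum over CP
Hadamard matrices of order~$n$. (A Hadamard matrix is a $\{\pm1\}$-matrix
$H$ with $HH^T=nI$.)

The last pivot of a Hadamard matrix is $\pm n$, so $G_H(n)\ge n$.
Cryer~\cite{Cryer} conjectured that $g(X)\le n$ for every real CP matrix,
with equality exactly for Hadamard matrices. This was refuted for general
matrices by Gould~\cite{Gould} and Edelman~\cite{Edelman}. The assertion
\begin{equation}\label{eq:conj}
G_H(n)=n
\end{equation}
survived as the \emph{complete pivoting conjecture for Hadamard matrices};
see \cite{DP,EM,KM} and \cite[Ch.~9]{Higham}. We show that it is false, and
that $G_H(n)$ is not bounded by any power of~$n$. More precisely,
$\log G_H(n)$ has order $(\log n)^2$ as $n$ runs through the powers of two.

Our method comes from the work of Brent, Osborn and Smith~\cite{BOS} on
maximal determinants.\footnote{For a border of width one, the idea goes back
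to Brown and Spencer~\cite{BS} and Best~\cite{Best}.}
They attach a border of signs to a Hadamard matrix and study the Schur
complement. Some of the signs are random, and Hoeffding's inequality keeps
the unwanted entries of the complement small. The others are chosen to
prevent cancellation in the entries that should be large. Complete pivoting
asks for the same kind of control, but over a long sequence of Schur
complements: in each of them, one designated entry has to be the largest.

We border most of a Sylvester matrix so that the Schur complement is a
prescribed integer matrix with large growth, and then enlarge the result to
a Hadamard matrix. Random signs make all the added columns harmless. Some of
the added rows are near copies of the intended pivot rows, and compete with
them. A deterministic choice of signs makes the intended row win each time.
The prescribed matrix is itself built by repeated random bordering.

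Earlier results are summarised in \S\ref{sec:earlier}, and the facts that we
need about Schur complements are in \S\ref{sec:Schur}. In
\S\ref{sec:lemmas} we prove lemmas on Sylvester matrices and on random
borders. The theorems are in \S\ref{sec:main}.
Theorem~\ref{thm:real} gives real matrices with large growth whose leading
submatrices have inverses not much larger than the pivots.
Theorem~\ref{thm:integer} converts them into matrices with small integer
entries, and Theorem~\ref{thm:embed} reproduces the pivots of such a matrix
inside a Hadamard matrix. Together these give Theorem~\ref{thm:main}, the
lower bound on $G_H(n)$.

\section{Earlier bounds on the growth factor}\label{sec:earlier}

Wilkinson~\cite{Wilkinson} proved that
\begin{equation}\label{eq:Wilkinson}
G(n)\le\bigl(n\cdot2\cdot3^{1/2}\cdots n^{1/(n-1)}\bigr)^{1/2}
 = n^{(1/4+o(1))\ln n}.
\end{equation}
Bisain, Edelman and Urschel~\cite{BEU} lowered the constant $1/4$ to about
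$0.208$. In the other direction, the counterexample of~\cite{Edelman,Gould}
has order $13$ and growth about $13.02$. Edelman and Urschel~\cite{EU}
showed that $G(n)>n$ for all $n\ge11$. They also showed that restricting the
entries to a set such as $\{0,1\}$ costs only a polynomial increase in the
order. Their reduction does not produce matrices with orthogonal rows.

We understand that Shah and Urschel~\cite{SU} have recently obtained a
quasi-polynomial lower bound on $G(n)$. We have not consulted their proof,
and we claim no priority for that bound, although it also follows from
Theorem~\ref{thm:real}. For our purposes a lower bound on $G(n)$ is not
enough, since we need the estimate on inverses in that theorem as well.

For Hadamard matrices, the first four pivots have absolute values $1,2,2,4$
and the last three have absolute values $n/2,n/2,n$; see Day and
Peterson~\cite{DP}. Equation~\eqref{eq:conj} is elementary for $n\le8$. It
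was proved for $n=12$ by Edelman and Mascarenhas~\cite{EM}, and for $n=16$
by Kravvaritis and Mitrouli~\cite{KM}. We know of no earlier example of a CP
Hadamard matrix whose growth factor exceeds its order.

\section{Pivots and Schur complements}\label{sec:Schur}

We write $\mx{X}$ for the largest absolute value of an entry of $X$, and
$\|X\|$, $\|X\|_F$ for the spectral and Frobenius norms. The leading
$s\times s$ submatrix of $X$ is $X[s]$. If
\begin{equation}\label{eq:blocks}
X=\begin{bmatrix}A&B\\C&D\end{bmatrix}
\end{equation}
and $A=X[s]$ is nonsingular, then $s$ steps of elimination leave the Schur
complement $X^{(s)}:=D-CA^{-1}B$; we put $X^{(0)}:=X$. Rows and columns keep
their original indices. Thus
\begin{equation}\label{eq:entry}
X^{(s)}_{ij}=x_{ij}-c^TX[s]^{-1}b,
\end{equation}
where $c$ and $b$ consist of the first $s$ entries of row $i$ and of
column~$j$. The pivot $p_{s+1}(X)$ is the top left entry of $X^{(s)}$.
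Eliminating $s'$ further rows from $X^{(s)}$ gives $X^{(s+s')}$.

We say that $X$ is \emph{CP for $m$ steps} if
$|p_{s+1}(X)|=\mx{X^{(s)}}>0$ for $0\le s<m$. A nonsingular matrix with this
property can be made CP by permuting only the rows and columns after the
$m$-th, and this leaves the first $m$ pivots unchanged.

\begin{lemma}\label{lemma:inverse}
In~\eqref{eq:blocks}, suppose that $\|A^{-1}B\|\le\alpha$ and
$\|CA^{-1}\|\le\beta$. If $S:=X^{(s)}[s']$ is nonsingular, then
\[\|X[s+s']^{-1}\|\le\|A^{-1}\|+\sqrt{(1+\alpha^2)(1+\beta^2)}\;\|S^{-1}\|.\]
\end{lemma}
\begin{proof}
Let $B'$ consist of the first $s'$ columns of $B$, and $C'$ of the first
$s'$ rows of~$C$. Take norms in the identity
\[X[s+s']^{-1}=\begin{bmatrix}A^{-1}&0\\0&0\end{bmatrix}
 +\begin{bmatrix}-A^{-1}B'\\I\end{bmatrix}S^{-1}
  \begin{bmatrix}-C'A^{-1}&I\end{bmatrix}.\qedhere\]
\end{proof}

The next lemma is well known; compare~\cite{DP}. Put
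$S_2:=\left[\begin{smallmatrix}1&1\\1&-1\end{smallmatrix}\right]$.
\begin{lemma}\label{lemma:double}
If $X$ is CP, then $X\otimes S_2$ is CP and $g(X\otimes S_2)=2g(X)$.
\end{lemma}
\begin{proof}
We have $(X\otimes S_2)^{(2s)}=X^{(s)}\otimes S_2$. If $p=p_{s+1}(X)$, this
matrix has entries of absolute value at most $|p|$ and begins with the block
$pS_2$. After one more step the pivot is $-2p$, and no entry exceeds $2|p|$
in absolute value.
\end{proof}

\section{Notation and preliminary lemmas}\label{sec:lemmas}

For a vector $x$, the Euclidean norm is $|x|$ and the sum of the absolute
values of the coordinates is $\|x\|_1$. The standard basis vectors are
$e_j$, and $\sign(0):=1$. A bound on ``the entries'' of a matrix always
refers to their absolute values.

We use two standard tail estimates. Part~(a) is Hoeffding's
inequality~\cite{Hoeffding}, and part~(b) is~\cite[Lemma~2.2]{Ball}.
\begin{proposition}\label{prop:tails}
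Let $a\in\R^r$ be nonzero, and let $\tau>0$.

\noindent{\rm(a)} If $\xi_1,\ldots,\xi_r$ are independent fair signs, then
\[\Pr\Bigl(\Bigl|\sum_i a_i\xi_i\Bigr|\ge\tau\Bigr)
 \le2\exp\bigl(-\tau^2/(2|a|^2)\bigr).\]
{\rm(b)} If $x$ is uniform on the unit sphere of $\R^r$, then
\[\Pr(|a^Tx|\ge\tau)\le2\exp\bigl(-r\tau^2/(2|a|^2)\bigr).\]
\end{proposition}

The Sylvester matrices are defined by $S_1:=[1]$ and
$S_{2m}:=S_m\otimes S_2$. They are Hadamard matrices, and
$S_{qd}=S_q\otimes S_d$. The first row and column of $S_m$ consist of ones,
every other column has sum zero, and the entrywise product of two rows is
again a row.

Our first lemma on these matrices says that their pivots remain dominant
when arbitrary columns of signs are adjoined.

\begin{lemma}\label{lemma:Sylvester}
Let $m$ be a power of two and $0\le s<m$. Then $S_m[s]$ is nonsingular. If
$c$ consists of the first $s$ entries of any row of $S_m$, and
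$w^T:=c^TS_m[s]^{-1}$, then
\[1+\|w\|_1\le|p_{s+1}(S_m)|.\]
\end{lemma}
\begin{proof}
For $s=0$ the vector $w$ is empty and both sides equal~$1$. We assume the
lemma for $S_m$ and prove it for $S_{2m}$. Fix $s<m$ and put
$p:=p_{s+1}(S_m)$.

We have $S_{2m}[2s]=S_m[s]\otimes S_2$. If $w$ belongs to row $i$ of $S_m$,
then $w\otimes e_a$ belongs to row $(i,a)$ of $S_{2m}$. Also
$S_{2m}^{(2s)}=S_m^{(s)}\otimes S_2$, so the next two pivots are $p$ and
$-2p$. This proves the claim at step $2s$, and shows that $S_{2m}[2s+1]$ is
nonsingular.

By the claim at step $2s$, we can clear the first $2s$ entries of any row
$x$ of $S_{2m}$ by subtracting a combination of the first $2s$ rows whose
coefficients have $\ell_1$-norm at most $|p|-1$. The reduced row has entries
at most~$|p|$. Hence its next entry is cleared by subtracting $\theta$ times
the reduced row number $2s+1$, where $|\theta|\le1$. The combination of the
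first $2s+1$ rows subtracted from $x$ in total has coefficients of
$\ell_1$-norm at most $(|p|-1)+|p|=2|p|-1$. This is the claim at step
$2s+1$.
\end{proof}

\begin{lemma}\label{lemma:lastblock}
Let $q\ge2$ and $d$ be powers of two, $m:=qd$ and $m':=m-d$. Index the rows
of $S_m=S_q\otimes S_d$ by pairs $(z,a)$ with $1\le z\le q$, $1\le a\le d$.
There are signs $\sigma_1,\ldots,\sigma_{q-1}$ with the following property.
If $c$ consists of the first $m'$ entries of row $(z,a)$, and
$b\in\R^{m'}$, then
\[c^TS_m[m']^{-1}b=
\begin{cases}
b_{(z,a)}&\text{if }z<q,\\[2pt]
-\sum_{y<q}\sigma_yb_{(y,a)}&\text{if }z=q.
\end{cases}\]
\end{lemma}
\begin{proof}
If $z<q$ then $c^T$ is a row of $S_m[m']$. For $z=q$, let $h$ be the last
column of $S_q$ and put $\sigma_y:=h_qh_y$. The other columns of $S_q$ are
orthogonal to~$h$. Therefore row $(q,a)$ of $S_m$, plus the sum over $y<q$
of $\sigma_y$ times row $(y,a)$, vanishes in the first $m'$ columns.
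\end{proof}

The following twisted Kronecker product is a case of a construction of
Di\c{t}\u{a}~\cite{Dita}.
\begin{lemma}\label{lemma:Dita}
Let $X$ be a $\{\pm1\}$-matrix and let $F$, $K$ be Hadamard matrices, all of
order~$m$. Then
\[h_{(i,u),(j,v)}:=x_{ij}\,f_{uj}\,k_{iv}\]
defines a Hadamard matrix $H$ of order $m^2$.
\end{lemma}
\begin{proof}
In the inner product of rows $(i,u)$ and $(i',u')$, the sum over $v$ is zero
unless $i=i'$. If $i=i'$, the inner product is $m\sum_jf_{uj}f_{u'j}$, which
is zero unless $u=u'$.
\end{proof}

We now turn to real matrices. In the rest of this section $\rho$ is larger
than a suitable absolute constant, and $r$ is an integer with
\begin{equation}\label{eq:range}
\rho^5\le r\le\rho^7.
\end{equation}
The next lemma gives a matrix whose pivots climb from $1$ to $\rho$ and then
stay there. The random updates reinforce each other on the diagonal and
cancel elsewhere.

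\begin{lemma}\label{lemma:ramp}
There is a real matrix $A$ of order $3r$ with the following properties.
\begin{enumerate}
\item[\rm(a)] For $0\le s\le r$, all diagonal entries of $A^{(s)}$ equal
$\rho^{s/r}$ and all other entries are at most~$1$. Moreover
$A^{(r)}=\rho I$.
\item[\rm(b)] $\|A\|\le\rho^2/2$, and $\|A[s]^{-1}\|\le12\rho^8$ for
$1\le s\le3r$.
\item[\rm(c)] There is an $r$-dimensional subspace $V\subset\R^{3r}$ such
that each $x\in V$ has $x_1=\cdots=x_r=0$ and $Ax=A^Tx=\rho x$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $\eta:=\rho^{1/r}-1$, so that $\eta\le2(\ln\rho)/r$. Define
\[\pi_j:=(1+\eta)^{\min(j-1,r)},\qquad
  \Delta:=\diag(\pi_1,\ldots,\pi_{3r}).\]
Then $1\le\pi_j\le\rho$, and for $0\le s\le r$ and $j>s$ we have
\begin{equation}\label{eq:telescope}
\pi_j=\pi_{s+1}+\eta\sum_{u=s+1}^{\min(j-1,r)}\pi_u.
\end{equation}
Let $N$ be the matrix of order $3r$ with $N_{ju}:=\sqrt\eta\,\xi_{ju}$ for
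$u\le\min(j-1,r)$, where the $\xi_{ju}$ are independent fair signs, and with
all other entries zero. Set
\[A:=(I+N)\,\Delta\,(I-N^T).\]
This is a triangular factorisation, so for $i,j>s$
\[A^{(s)}_{ij}=\sum_{u>s}\pi_u\,(I+N)_{iu}\,(I-N)_{ju}.\]
In particular $A^{(r)}=\rho I$. By~\eqref{eq:telescope}, the diagonal
entries of $A^{(s)}$ equal $\pi_{s+1}=\rho^{s/r}$ for $s\le r$. If $i\ne j$,
then
\[A^{(s)}_{ij}=\pi_jN_{ij}-\pi_iN_{ji}
 -\eta\sum_{u=s+1}^{\min(i-1,j-1,r)}\pi_u\,\xi_{iu}\xi_{ju}.\]
The first two terms contribute at most $\rho\sqrt\eta\le1/2$, as one of them
is zero. The products $\xi_{iu}\xi_{ju}$ are independent fair signs, and the
squares of their coefficients sum to at most
$r\eta^2\rho^2\le4(\ln\rho)^2/\rho^3$. By Proposition~\ref{prop:tails}(a),
the last term exceeds $1/2$ in absolute value with probability at most
$2e^{-\rho}$. There are $O(\rho^{21})$ triples $(i,j,s)$, so (a) holds with
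probability $1-o(1)$ as $\rho\to\infty$.

To bound $\|N\|$, take a $1/4$-net of the unit sphere of $\R^{3r}$ with at
most $9^{3r}$ points. Then $\|N\|\le2\max|x^TNy|$, where $x$ and $y$ range
over the net~\cite[Ch.~4]{Vershynin}. For each such pair,
$\Pr(|x^TNy|\ge3\sqrt{3r\eta})\le2e^{-4.5\cdot3r}$. Since $81<e^{4.5}$, with
probability $1-o(1)$ we have
$\|N\|\le6\sqrt{3r\eta}\le15\sqrt{\ln\rho}$. In that case
$\|A\|\le\rho(1+\|N\|)^2\le\rho^2/2$.

Let $y_j^T$ be row $j$ of $(I+N)^{-1}$, so that
$y_j=e_j-\sum_{u<j}N_{ju}y_u$. For $u<j$, the vector $y_u$ is orthogonal to
$e_j$ and independent of row $j$ of~$N$. Hence
\[E|y_j|^2=1+\eta\sum_{u=1}^{\min(j-1,r)}E|y_u|^2,\]
and comparison with~\eqref{eq:telescope} gives $E|y_j|^2=\pi_j$. Thus
$E\|(I+N)^{-1}\|_F^2\le3r\rho$, and likewise for $I-N$. By Markov's
inequality, with probability at least $1/2$ both squared norms are at most
$12r\rho$. Taking a leading submatrix commutes with inverting a triangular
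matrix, and $\pi_j\ge1$, so we then have
$\|A[s]^{-1}\|\le12r\rho\le12\rho^8$ for all~$s$. Some choice of signs
therefore satisfies both (a) and~(b).

Finally, only the first $r$ columns of $N$ are nonzero. The conditions
$x_1=\cdots=x_r=0$ and $N^Tx=0$ thus define a subspace of dimension at
least~$r$. On it we have $Nx=0$ and $\Delta x=\rho x$, which gives~(c).
\end{proof}

\begin{definition}\label{defn:tame}
A real matrix $M$ of order $r$ is \emph{$\kappa$-tame} (for the given
$\rho$) if it is CP, all its pivots are at least $1$, $\mx{M}=1$,
$\|M\|\le\rho^2$, and
\[\|M[s]^{-1}\|\le\kappa\,p_{s+1}(M)\qquad(1\le s<r).\]
\end{definition}

One random border multiplies the pivots of a tame matrix by $\rho/4$, while
the order and the parameter $\kappa$ grow only by constant factors.

\begin{lemma}\label{lemma:border}
Let $M$ be $\kappa$-tame of order $r$, where $\kappa\ge\rho^9$. Then there
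is a $5\kappa$-tame matrix $\widetilde M$ of order $4r$ whose first $3r$
pivots are at most $\rho$ and which satisfies
$\widetilde M^{(3r)}=(\rho/4)M$.
\end{lemma}
\begin{proof}
Take $A$ and $V$ from Lemma~\ref{lemma:ramp}. Let the columns of the
$3r\times r$ matrix $U_0$ be an orthonormal basis of~$V$. Put $U:=U_0Q$,
where $Q$ is a uniformly random orthogonal matrix of order~$r$. Let $P_s$ be
the projection of $\R^{3r}$ onto the first $s$ coordinates. We claim that,
for some $Q$,
\begin{equation}\label{eq:flat}
\mx{\rho^2U}\le1,\qquad\mx{MU^T}\le1,\qquad
\mx{MU^TP_sU}\le2\quad(1\le s\le3r).
\end{equation}

Each entry of the first two matrices has the form $y^TQw$, with $y$ and $w$
fixed, $|y|\le1$ and $|w|\le\rho^2$. By Proposition~\ref{prop:tails}(b), it
exceeds $1$ in absolute value with probability at most
$2\exp(-r/(2\rho^4))$. For entry $(i,j)$ of the third matrix, write
$M^Te_i=m_{ij}e_j+w$, where $w\perp e_j$ and $|w|\le\rho^2$. With
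$y:=U_0^TP_sU_0Qe_j$, the entry is
\[m_{ij}\,y^TQe_j+y^TQw.\]
Since $|y|\le1$, the first term is at most $1$ in absolute value.
Conditionally on $Qe_j$, the vector $y$ is fixed and $Qw$ is uniform on the
sphere of radius $|w|$ in the hyperplane orthogonal to $Qe_j$. Hence the
second term exceeds $1$ in absolute value with probability at most
$2\exp(-(r-1)/(2\rho^4))$. By~\eqref{eq:range}, each of these $O(\rho^{21})$
probabilities is at most $2e^{-\rho/4}$. This proves the claim.

Fix such a $Q$, and define
\[\widetilde M:=\begin{bmatrix}A&B\\C&0\end{bmatrix},\qquad
  B:=\tfrac12\rho^2U,\qquad C:=-\tfrac12MU^T.\]
Then $\mx{\widetilde M}=1$ and
$\|\widetilde M\|\le\|A\|+\rho^2/2\le\rho^2$.

The first $r$ rows of $B$ and the first $r$ columns of $C$ vanish. The first
$r$ elimination steps therefore alter only $A$, and by
Lemma~\ref{lemma:ramp}(a) they obey the pivoting rule. After them, the
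remaining part of $A$ is $\rho I$. The next $2r$ steps have pivot $\rho$ and
alter only the lower right block. After $s$ steps in all, where
$r\le s\le3r$, this block is
\[-\rho^{-1}CP_sB=(\rho/4)\,MU^TP_sU.\]
By~\eqref{eq:flat} its entries are at most $\rho/2$, and for $s=3r$ it
equals $(\rho/4)M$. So $\widetilde M$ is CP, with pivots at least~$1$.

It remains to bound the inverses. For $s\le3r$ we have
$\|\widetilde M[s]^{-1}\|\le12\rho^8\le\kappa$. By
Lemma~\ref{lemma:ramp}(c), $A^{-1}B=(\rho/2)U$ and
$CA^{-1}=-MU^T/(2\rho)$. Both have norm at most $\rho/2$. Let $1\le s<r$ and
$\widetilde p:=p_{3r+s+1}(\widetilde M)=(\rho/4)p_{s+1}(M)$. Then
Lemma~\ref{lemma:inverse} gives
\begin{align*}
\|\widetilde M[3r+s]^{-1}\|
&\le12\rho^8+\Bigl(1+\frac{\rho^2}4\Bigr)\frac4\rho\,\kappa\,p_{s+1}(M)\\
&=12\rho^8+\Bigl(4+\frac{16}{\rho^2}\Bigr)\kappa\widetilde p
\;\le\;5\kappa\widetilde p.\qedhere
\end{align*}
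\end{proof}

\section{Lower bounds on $G(n)$ and $G_H(n)$}\label{sec:main}

Throughout this section $t$ is a sufficiently large integer and
$\rho:=2^t$. All orders will be bounded by fixed powers of $\rho$, whereas
the growth will be about~$\rho^t$.

\begin{theorem}\label{thm:real}
There is a $\rho^{12}$-tame matrix $M$ of order $\rho^7$ whose pivots are at
most $\rho^t$ and whose last pivot is $(\rho/4)^t$.
\end{theorem}
\begin{proof}
The identity matrix of order $\rho^5$ is $\rho^9$-tame. Apply
Lemma~\ref{lemma:border} to it $t$ times. The final order is
$4^t\rho^5=\rho^7$, so~\eqref{eq:range} holds at each application. The final
parameter is $5^t\rho^9\le\rho^{12}$. After $i$ applications the pivots are
at most $\rho^i$, and the last one is $(\rho/4)^i$.
\end{proof}

Rounding $M$ to $O(t)$ binary digits might destroy its growth. Instead we
keep many more digits and store them in extra rows and columns, in the
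spirit of the reduction in~\cite{EU}. We also scale the rows and columns to
remove ties. The properties needed later are collected in the following
definition.

\begin{definition}\label{defn:adm}
An integer matrix $Y$ of order $d$ is \emph{admissible} if $\mx{Y}\le8d^2$
and, for $0\le s<d$, the pivot $p=p_{s+1}(Y)$ satisfies:
\begin{enumerate}
\item[(i)] $p\ge1$;
\item[(ii)] every other entry of $Y^{(s)}$ is at most $(1-1/(4d))\,p$;
\item[(iii)] $\|Y[s]^{-1}\|\le p$ if $s\ge1$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{thm:integer}
There is an admissible matrix of order $d=\rho^8$ whose last pivot is at
least $(\rho/4)^t$.
\end{theorem}
\begin{proof}
Let $M$ be as in Theorem~\ref{thm:real}. Put $k:=\rho^7$, $L:=\rho-1$ and
$\varepsilon:=2^{-L}$. Truncating binary expansions gives matrices
$C_1,\ldots,C_L$ with entries in $\{0,\pm1\}$ such that
\[M_*:=\sum_{\ell=1}^L2^{-\ell}C_\ell\]
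satisfies $\mx{M_*}\le1$ and $\mx{M_*-M}\le\varepsilon$.

For $1\le s<k$ we have $\|M[s]^{-1}\|\le\Gamma:=\rho^{t+12}$. Note that
\[5k^2\Gamma^2\varepsilon=2^{-\rho+O(t^2)}\le\rho^{-10}.\]
As $\|M_*[s]-M[s]\|\le k\varepsilon\le1/(2\Gamma)$, the matrix $M_*[s]$ is
nonsingular and $\|M_*[s]^{-1}-M[s]^{-1}\|\le2k\Gamma^2\varepsilon$. The
vectors $b,c$ in~\eqref{eq:entry} have length at most $\sqrt k$, and change
by at most $\varepsilon\sqrt k$ when $M$ is replaced by~$M_*$. Therefore,
for $0\le s<k$,
\[\mx{M_*^{(s)}-M^{(s)}}
 \le\varepsilon+2k\Gamma\varepsilon+2k^2\Gamma^2\varepsilon\le\rho^{-10}.\]
Writing $p_*:=p_{s+1}(M_*)$, we obtain $p_*\ge p_{s+1}(M)/2\ge1/2$ and
\begin{equation}\label{eq:Mstar}
\mx{M_*^{(s)}}\le(1+4\rho^{-10})\,p_*,\qquad
\|M_*[s]^{-1}\|\le3\rho^{12}p_*.
\end{equation}

Consider the following integer matrix of order $k(L+1)=d$, in which all
blocks have order $k$ and blank blocks are zero:
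\[Z:=\left[\begin{array}{cccc|c}
2I&&&&-I\\
-I&2I&&&\\
&\ddots&\ddots&&\\
&&-I&2I&\\ \hline
C_1&C_2&\cdots&C_L&0
\end{array}\right]
=\begin{bmatrix}P&B\\C&0\end{bmatrix}.\]
Block $\ell$ of $P^{-1}B$ is $-2^{-\ell}I$, so $Z^{(kL)}=M_*$.

Let $s<kL$. Since $P$ is lower triangular, the first $s$ steps leave columns
$s+1,\ldots,kL$ unchanged, and $p_{s+1}(Z)=2$. For one of the last $k$
columns, the vector $Z[s]^{-1}b$ in~\eqref{eq:entry} is an initial segment
of a column of $P^{-1}B$, and so has $\ell_1$-norm less than~$1$. The
off-diagonal entries of $Z$ are at most $1$, and the last diagonal block is
zero. Hence $\mx{Z^{(s)}}=2$.

Next, $\|P-2I\|\le1$ gives $\|P[s]^{-1}\|\le1$ for all $s\le kL$. Thus
$\|P^{-1}B\|\le1$ and $\|CP^{-1}\|\le\|C\|_F\le k\sqrt L$, where
$1+k^2L\le\rho^{15}$. Combining these facts with~\eqref{eq:Mstar} and
Lemma~\ref{lemma:inverse}, we see that for all $s<d$ the pivot
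$p=p_{s+1}(Z)$ satisfies
\[p\ge\frac12,\qquad\mx{Z^{(s)}}\le\Bigl(1+\frac1{4d}\Bigr)p,\qquad
  \|Z[s]^{-1}\|\le\rho^{20}p.\]

Finally put $Y:=WZW$, where $W$ is diagonal with entries $w_i:=2d-i$. Then
$\mx{Y}\le8d^2$ and $Y^{(s)}_{ij}=w_iw_jZ^{(s)}_{ij}$. Each pivot of $Y$ is
at least $d^2$ times the corresponding pivot of~$Z$. This gives (i) and the
bound on the last pivot. If $i,j>s$ are not both equal to $s+1$, then
$w_iw_j\le(1-1/(2d))w_{s+1}^2$, and (ii) follows. For (iii),
\[\|Y[s]^{-1}\|\le d^{-2}\rho^{20}p_{s+1}(Z)
 \le d^{-4}\rho^{20}p_{s+1}(Y)\le p_{s+1}(Y).\qedhere\]
\end{proof}

We now come to the passage from integer matrices to Hadamard matrices.

\begin{theorem}\label{thm:embed}
Let $d$ be a sufficiently large power of two, and let $Y$ be an admissible
matrix of order~$d$. Then there is a CP Hadamard matrix of order
$256\,d^{24}$ that has $d^9p_1(Y),\ldots,d^9p_d(Y)$ among its pivots.
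\end{theorem}
\begin{proof}
Put
\[T:=d^9Y,\qquad q:=16d^{11},\qquad m:=qd,\qquad m':=m-d,\qquad
  \mu:=d^6/10.\]
The entries of $T$ are even and at most $q/2$. We use the row labels $(z,a)$
and the signs $\sigma_y$ of Lemma~\ref{lemma:lastblock}.

\medskip\noindent\emph{The deterministic signs.}
For $0\le s<j\le d$, define $v^{s,j}\in\R^d$ as follows. Its $j$-th
coordinate is~$1$. Its first $s$ coordinates form the vector $-Y[s]^{-1}b$,
where $b$ consists of the first $s$ entries of column $j$ of~$Y$. Its other
coordinates are zero. By Definition~\ref{defn:adm},
\begin{equation}\label{eq:v}
\|v^{s,j}\|_1\le1+8d^3p_{s+1}(Y)\le9d^3p_{s+1}(Y).
\end{equation}
We choose
\begin{equation}\label{eq:signs}
\epsilon_{aj}:=\sign\bigl(v^{a-1,a}_j\bigr)\qquad(1\le a,j\le d).
\end{equation}

Let $X$ be a $\{\pm1\}$-matrix of order $m$ whose first $m'$ columns are
those of~$S_m$. We call its last $d$ columns the \emph{border columns} and
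number them $1,\ldots,d$. Border column $j$ is a vector $b$ of signs chosen
so that
\begin{equation}\label{eq:border}
b_{(q,a)}=\epsilon_{aj},\qquad
\sum_{y<q}\sigma_yb_{(y,a)}=t_{aj}-\epsilon_{aj}\qquad(1\le a\le d).
\end{equation}
This is possible because $t_{aj}-\epsilon_{aj}$ is odd and has absolute
value at most $q-1$, and different values of $a$ involve different
coordinates. By Lemma~\ref{lemma:lastblock}, $X^{(m')}=T$.

\medskip\noindent\emph{The random signs.}
Apply Lemma~\ref{lemma:Dita} to $X$, with $F=S_m$ and with $K$ obtained from
$S_m$ by a uniformly random permutation of the rows. This gives a Hadamard
matrix $H$ of order $m^2=256\,d^{24}$. List the rows $(i,1)$ and the columns
$(j,1)$ first, so that $H[m]=X$. We call the remaining columns \emph{outer}.

The first $m$ entries of the outer column $(j,v)$ are $b_i=x_{ij}k_{iv}$.
Here $v\ne1$, so column $v$ of $K$ is distributed as a vector of $m$
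independent fair signs conditioned to have sum zero. The conditioning event
has probability at least $1/(m+1)$. By Proposition~\ref{prop:tails}(a) and
the inequality $\mu-1\ge d^6/20$, the bound
\begin{equation}\label{eq:outer}
\Bigl|\sum_{y<q}\sigma_yb_{(y,a)}\Bigr|\le\mu-1
\end{equation}
fails for a given $a$ with probability at most
\[2(m+1)\exp\Bigl(-\frac{d^{12}}{800q}\Bigr)=2(m+1)\,e^{-d/12800}.\]
There are fewer than $m^2d$ choices of $(j,v,a)$, and $m=16d^{12}$. For
large $d$ we can therefore fix $K$ so that~\eqref{eq:outer} holds for all
outer columns and all~$a$. We shall show that $H$ is CP for $m$ steps.

\medskip\noindent\emph{The first $m'$ steps.}
In the first $m'$ columns, row $(i,u)$ of $H$ agrees with the entrywise
product of rows $i$ and $u$ of~$S_m$. This product is a row of $S_m$, whose
label we call the \emph{type} of row $(i,u)$. Let $s<m'$.
By~\eqref{eq:entry}, each entry of $H^{(s)}$ has the form $\pm1-w^Tb$, where
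$b$ is a vector of signs and $w$ is as in Lemma~\ref{lemma:Sylvester}. Hence
\[\mx{H^{(s)}}\le|p_{s+1}(S_m)|=|p_{s+1}(H)|,\]
and $H$ is CP for $m'$ steps.

Put $R:=H^{(m')}$, and number its rows and columns from~$1$, so that
$R[d]=T$. By Lemma~\ref{lemma:lastblock} and~\eqref{eq:outer}, all entries
of $R$ in outer columns are at most~$\mu$. Now take a row of $R$, and let
$c\in\R^d$ consist of its entries in the border columns. By
Lemma~\ref{lemma:lastblock} and~\eqref{eq:border}, there are two cases.
\begin{enumerate}
\item[(A)] The type is $(z,a)$ with $z<q$. Then $c_j\in\{0,\pm2\}$ for
all~$j$.
\item[(B)] The type is $(q,a)$. Then $c_j=t_{aj}+\delta_j$, where
$\delta_j\in\{0,-2\epsilon_{aj}\}$ for all~$j$.
\end{enumerate}
Indeed, in case (B), $\delta_j+\epsilon_{aj}$ is the original entry of $H$
in this row and in border column~$j$.

\medskip\noindent\emph{The next $d$ steps.}
Let $0\le s<d$ and $p:=p_{s+1}(Y)$. The pivot of $R^{(s)}$ is $d^9p$, and we
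must show that no entry of $R^{(s)}$ is larger in absolute value.

Consider first an outer column. In both cases the coordinates of $c$ are at
most $9d^{11}$, and $\|T[s]^{-1}\|\le p/d^9$. By~\eqref{eq:entry}, the entry
is at most
\[\mu+\bigl(9d^{11}\sqrt d\,\bigr)\,\frac p{d^9}\,\bigl(\mu\sqrt d\,\bigr)
 \le10d^3\mu p=d^9p.\]

In border column $j>s$, the entry is $c^Tv^{s,j}$. In case~(A) it is at most
$18d^3p\le d^9p$, by~\eqref{eq:v}. In case~(B) it equals
\begin{equation}\label{eq:copy}
T^{(s)}_{aj}+\delta^Tv^{s,j},\qquad\text{where}\quad
|\delta^Tv^{s,j}|\le18d^3p
\end{equation}
and $T^{(s)}_{aj}$ is read as zero for $a\le s$. If $(a,j)\ne(s+1,s+1)$,
then Definition~\ref{defn:adm}(ii) bounds the absolute value
of~\eqref{eq:copy} by
\[d^9p-d^8p/4+18d^3p\le d^9p.\]
If $a=j=s+1$, then $T^{(s)}_{aj}=d^9p$. In this case the
choice~\eqref{eq:signs} gives $\delta_iv^{s,j}_i\le0$ for every~$i$.
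So~\eqref{eq:copy} lies between $d^9p-18d^3p\ge0$ and $d^9p$.

Thus $H$ is CP for $m$ steps, and the last $d$ of these steps have the
required pivots. Permuting the remaining rows and columns gives a CP
Hadamard matrix with the same first $m$ pivots.
\end{proof}

\begin{theorem}\label{thm:main}
If $n$ is a sufficiently large power of two, then
\[G_H(n)\ge n^{c\log_2n},\qquad\text{where }c=1/192^2.\]
In particular, the conjecture~\eqref{eq:conj} is false.
\end{theorem}
\begin{proof}
Write $n=2^\nu$ and take $t:=\lfloor(\nu-8)/192\rfloor$.
Theorems~\ref{thm:integer} and~\ref{thm:embed}, with $d=2^{8t}$, give a CP
Hadamard matrix of order $2^{192t+8}\le n$ that has a pivot of size at least
\[d^9(\rho/4)^t=2^{t^2+70t}\ge2^{(t+2)^2}\ge2^{(\nu/192)^2}.\]
Its first pivot is $\pm1$. By Lemma~\ref{lemma:double}, we can double the
order repeatedly until it is $n$, without decreasing the growth factor.
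\end{proof}

\begin{corollary}\label{cor:order}
As $n\to\infty$ through powers of two, $\log G_H(n)=\Theta((\log n)^2)$.
\end{corollary}
\begin{proof}
Combine Theorem~\ref{thm:main} with~\eqref{eq:Wilkinson}.
\end{proof}

\begin{corollary}\label{cor:orthogonal}
For every $n$ there is a CP orthogonal matrix of order $n$ whose growth
factor is at least $n^{(c-o(1))\log_2n}$ as $n\to\infty$.
\end{corollary}
\begin{proof}
Let $h$ be the largest power of two not exceeding $n$, and let $H$ be a CP
Hadamard matrix of order $h$ with $g(H)=G_H(h)$. The direct sum
$I_{n-h}\oplus h^{-1/2}H$ is orthogonal and CP, and its growth factor is at
least $h^{-1/2}G_H(h)$.
\end{proof}

\begin{remark}
Pivoting on a Hadamard matrix involves ties, and the
conjecture~\eqref{eq:conj} concerns all ways of breaking them. Our matrices
are already CP. In exact arithmetic, any implementation that keeps the
current pivot when it is tied for largest will make no interchanges, and
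will meet the growth of Theorem~\ref{thm:main}. We do not claim that every
way of breaking ties gives large growth.
\end{remark}

\begin{remark}
We have not tried to optimise $c$, and the proof gives counterexamples only
in very large orders. It does not determine the least order, necessarily at
least $20$, for which~\eqref{eq:conj} fails. Nor does it decide whether the
growth factor can exceed $n$ for matrices obtained from $S_n$ itself by
permuting rows and columns.
\end{remark}

\begin{thebibliography}{99}
{\small
\bibitem{Ball}
K. Ball, An elementary introduction to modern convex geometry, in
\emph{Flavors of Geometry}, MSRI Publications, Vol.~31, Cambridge University
Press, 1997, 1--58.

\bibitem{Best}
M. R. Best, The excess of a Hadamard matrix,
\emph{Indag.\ Math.\ }\textbf{39} (1977), 357--361.

\bibitem{BEU}
A. Bisain, A. Edelman and J. Urschel, A new upper bound for the growth
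factor in Gaussian elimination with complete pivoting,
\emph{Bull.\ London Math.\ Soc.\ }\textbf{57} (2025).

\bibitem{BOS}
R. P. Brent, J. H. Osborn and W. D. Smith, \emph{Lower bounds on maximal
determinants of $\pm1$ matrices via the probabilistic method},
arXiv:1211.3248, 2012.

\bibitem{BS}
T. A. Brown and J. H. Spencer, Minimization of $\pm1$ matrices under line
shifts, \emph{Colloq.\ Math.\ }\textbf{23} (1971), 165--171.

\bibitem{Cryer}
C. W. Cryer, Pivot size in Gaussian elimination,
\emph{Numer.\ Math.\ }\textbf{12} (1968), 335--345.

\bibitem{DP}
J. Day and B. Peterson, Growth in Gaussian elimination,
\emph{Amer.\ Math.\ Monthly} \textbf{95} (1988), 489--513.

\bibitem{Dita}
P. Di\c{t}\u{a}, Some results on the parametrization of complex Hadamard
matrices, \emph{J.~Phys.~A} \textbf{37} (2004), 5355--5374.

\bibitem{Edelman}
A. Edelman, The complete pivoting conjecture for Gaussian elimination is
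false, \emph{Mathematica Journal} \textbf{2} (1992), 58--61.

\bibitem{EM}
A. Edelman and W. Mascarenhas, On the complete pivoting conjecture for a
Hadamard matrix of order~12, \emph{Linear and Multilinear Algebra}
\textbf{38} (1995), 181--187.

\bibitem{EU}
A. Edelman and J. Urschel, Some new results on the maximum growth factor in
Gaussian elimination, \emph{SIAM J.\ Matrix Anal.\ Appl.\ }\textbf{45}
(2024), 967--991.

\bibitem{Gould}
N. Gould, On growth in Gaussian elimination with complete pivoting,
\emph{SIAM J.\ Matrix Anal.\ Appl.\ }\textbf{12} (1991), 354--361.

\bibitem{Higham}
N. J. Higham, \emph{Accuracy and Stability of Numerical Algorithms},
2nd edition, SIAM, 2002.

\bibitem{Hoeffding}
W. Hoeffding, Probability inequalities for sums of bounded random variables,
\emph{J.\ Amer.\ Statist.\ Assoc.\ }\textbf{58} (1963), 13--30.

\bibitem{KM}
C. Kravvaritis and M. Mitrouli, The growth factor of a Hadamard matrix of
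order 16 is~16, \emph{Numer.\ Linear Algebra Appl.\ }\textbf{16} (2009),
715--743.

\bibitem{SU}
R. Shah and J. Urschel, \emph{Entry growth in Gaussian elimination},
preprint, 2026. (Cited from memory, for attribution only.)

\bibitem{Vershynin}
R. Vershynin, \emph{High-Dimensional Probability}, Cambridge University
Press, 2018.

\bibitem{Wilkinson}
J. H. Wilkinson, Error analysis of direct methods of matrix inversion,
\emph{J.~ACM} \textbf{8} (1961), 281--330.
}
\end{thebibliography}
\end{document}
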